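\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{Step #1.}\ }
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
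\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dN}{\mathfrak{d}_N}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\epsilon}

\title[Non-Gradient Zero-Range Dynamics]{Non-Gradient Zero-Range Dynamics: Large Deviations with Unbounded and Degenerate Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a large deviation principle, with matching bounds, from the hydrodynamic limit of zero-range dynamics whose jump rate grows like $k^\alpha$, $\alpha\ge1$, and whose jump kernel depends on the surrounding configuration. The dynamics need be neither gradient nor reversible, and the dimension is arbitrary. The particle size is either fixed or tends to zero at any rate. For $\alpha>1$ the limiting diffusivity is unbounded, and in the second regime it is also degenerate. The proof regards a probability density on configurations as a function of the position of one added particle, and applies the Sobolev inequality and two-scale compactness in that variable.
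\end{abstract}

\maketitle

\section{Introduction}

Macroscopic fluctuation theory \cite{MFT} predicts that the dynamical large deviations of a diffusive particle system are determined by its diffusivity and its mobility. Existing proofs need either a bounded and nondegenerate diffusivity, or a microscopic current which is an exact discrete gradient. Even for gradient systems, unbounded diffusivity has been a serious obstacle. For the symmetric zero-range process with rate $k^\alpha$, Gess and Heydecker \cite{GH1,GH2} prove the large deviation principle when the particle size $\chi_N$ tends to zero, and leave open the classical scaling in which it is fixed.

We treat both scalings, and at the same time remove the gradient condition and reversibility. A configuration is an element $\eta$ of $X_N:=(\chi_N\N)^{(\Z/N\Z)^d}$. We write $\eta^{\pm x}:=\eta\pm\chi_N1_x$ and $\tau_x\eta:=\eta(x+\cdot)$. Fix a finite set $\Lambda\subset\Z^d$ containing $0,e_1,\dots,e_d$. For each site $x$ and each $y,y'\in\Lambda$, a particle jumps from $x+y$ to $x+y'$ at rate
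\begin{equation}\label{rates}
\frac{N^2}{\chi_N}\,g(\eta(x+y))\,c_{yy'}\big(\tau_x\eta^{-(x+y)}\big).
\end{equation}
On $\V:=\{\xi\in\R^\Lambda:\xi_0=0\}$ define matrices $A=A(\eta)$ and $S=S(\eta)$ by
\[
\xi\cdot A\zeta:=\sum_{y,y'\in\Lambda}c_{yy'}\,\xi_y(\zeta_y-\zeta_{y'}),\qquad S:=\tfrac12(A+A^{\mathsf T}).
\]
A function is called \emph{local} if it is bounded, continuous and depends on finitely many coordinates. We assume the following throughout.
\begin{enumerate}[label=(H\arabic*)]
\item Either $\chi_N\equiv1$, or $1\ge\chi_N\to0$. We put $\chi:=\lim\chi_N\in\{0,1\}$.
\item The rate $g$ is continuous on $[0,\infty)$ and smooth on $(0,\infty)$, with $g(0)=0$ and $g'(r)\asymp r^{\alpha-1}$ for some $\alpha\ge1$.
\item The $c_{yy'}\ge0$ are local functions which are \emph{balanced}, $\sum_{y'}c_{yy'}=\sum_{y'}c_{y'y}$ for all $y$, and \emph{elliptic}, $\xi\cdot S\xi\ge c_0|\xi|^2$ on $\V$ for some $c_0>0$.
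\end{enumerate}
The process of \cite{GH1,GH2} has $g(r)=r^\alpha$, $\Lambda=\{0,e_1,\dots,e_d\}$ and $c_{0e_i}=c_{e_i0}=\frac12$. If $\frac12$ is replaced by arbitrary local functions $c_i(\eta)$ bounded away from zero, the process is reversible but in general not gradient. Kernels carried by oriented cycles, such as $c_{01}=c_{12}=c_{20}=c(\eta)$ in $d=1$, give non-reversible examples.

The limit is described by a nonlinearity $\varphi$ with $\varphi'(r)\asymp\chi+r^{\alpha-1}$, and by a continuous, bounded, uniformly positive symmetric matrix $a(r)$ obtained from a corrector problem. These are defined in Section \ref{sec:prelim}, together with the local equilibria $\Pi^N_\gamma$, the relative entropy $\cH(\cdot|\gamma)$, the path space $\mathbb D$ and the class $\cR$ of paths with finite entropy dissipation.

\begin{theorem}\label{thm:LDP}
Let $d\ge1$, $T<\infty$ and $\gamma\in C(\T,(0,\infty))$, and let $\eta_0$ have law $\Pi^N_\gamma$. Then the empirical measures $\pi^N_t:=N^{-d}\sum_x\eta_t(x)\delta_{x/N}$, $t\le T$, satisfy a large deviation principle in $\mathbb D$ with speed $s_N:=N^d/\chi_N$ and a good rate function $\cI_\gamma$. It is infinite outside $\cR$, and on $\cR$ it is
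\begin{equation}\label{rate}
\cI_\gamma(\rho)=\cH(\rho_0|\gamma)+\frac14\inf_G\int_0^T\!\!\int_{\T}G\cdot a(\rho)^{-1}G\,dx\,dt,
\end{equation}
where the infimum is over $G\in L^2([0,T]\times\T,\R^d)$ for which $\rho$ solves the skeleton equation
\begin{equation}\label{sk}
\partial_t\rho=\nabla\cdot\big(a(\rho)\nabla\varphi(\rho)\big)-\nabla\cdot\big(\varphi(\rho)^{1/2}G\big).
\end{equation}
\end{theorem}

This is the rate function of macroscopic fluctuation theory, with diffusivity $a\varphi'$ and mobility $a\varphi$. For the process of \cite{GH2} one has $a=\frac12\mathrm{Id}$. The case $\chi=0$ is then \cite[Theorem 1]{GH2}, and the case $\chi=1$ is the one left open there.

\subsection{Statement of Results}

The rate function has a single zero, so the law of large numbers follows. For superlinear rates and non-gradient kernels we know of no earlier proof of it.

\begin{corollary}\label{cor:hydro}
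Equation \eqref{sk} with $G=0$ and $\rho_0=\gamma$ has exactly one solution in $\cR$. The probability that $\pi^N$ lies outside a given neighbourhood of it is exponentially small in $s_N$.
\end{corollary}

The first ingredient of Theorem \ref{thm:LDP} controls large occupation numbers. In \cite[Theorem 3]{GH2}, a multiscale argument bounds $\eta^\alpha$ in an Orlicz norm which depends on the sequence $\chi_N\to0$. We gain a fixed power, in both regimes. Let $X_{N,b}:=\{\eta:N^{-d}\sum_x\eta(x)\le b\}$, and write $\PP_\gamma,\E_\gamma$ for the process started from $\Pi^N_\gamma$.

\begin{theorem}[Integrability]\label{thm:int}
Let $0<\kappa<1$ with $\kappa\le2/d$. For every $b<\infty$ there is $\beta>0$ such that
\[
\limsup_N\frac1{s_N}\log\E_\gamma\Big[\exp\Big(\beta s_N\int_0^TN^{-d}\sum_x\eta_t(x)^{\alpha+\kappa}dt\Big)1(\eta_0\in X_{N,b})\Big]<\infty.
\]
\end{theorem}

The second ingredient replaces the one-block, two-block and gradient replacement estimates. Let $\Pi^N$ be the invariant measure of fugacity one, with expectation $\E_\Pi$ and $L^2$-norm $\|\cdot\|$. For $u:X_N\to\R$ put
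\begin{equation}\label{notation}
\begin{gathered}
u_x(\eta):=u(\eta^{+x}),\qquad \nabla_Nu(x,\eta):=\big(N(u_{x+y}-u_x)\big)_{y\in\Lambda}\in\V,\\
\bE:=N^{-d}\sum_x\E_\Pi,\qquad \dN(u):=\bE|\nabla_Nu|^2 .
\end{gathered}
\end{equation}
Let $\cU_{N,b}$ be the set of $u\ge0$ supported on $X_{N,b}$ with $\|u\|=1$, and let $m:=\varphi^{1/2}$. The statement also uses the local equilibrium average $\langle\cdot\rangle_\rho$, test functions and test fields, and admissible fields, all defined in Section \ref{sec:forms}. An admissible field is the sum of $\nabla\log m(\rho)$ and a microscopic corrector.

\begin{theorem}[Two-Scale Compactness]\label{thm:two}
Let $\pi$ be a finite measure on $\T$. Along a sequence $N\to\infty$, let $u=u^N\in\cU_{N,b}$ satisfy $\sup_N\dN(u)<\infty$, and suppose that $\pi^N\to\pi$ in probability under $u^2\Pi^N$. Then $\pi=\rho\,dx$ with $m(\rho)\in H^1(\T)$. Moreover there are a subsequence and a field $\xi$, admissible for $\rho$, such that for all test functions $\Psi$ and test fields $\Theta$,
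\begin{equation}\label{two}
\begin{gathered}
\bE[u_x^2\Psi]\to\langle\Psi\rangle_\rho,\qquad \bE[u_x\nabla_Nu\cdot\Theta]\to\langle\xi\cdot\Theta\rangle_\rho,\\
\liminf_N\bE[\nabla_Nu\cdot S\nabla_Nu]\ge\langle\xi\cdot S\xi\rangle_\rho .
\end{gathered}
\end{equation}
\end{theorem}

\subsection{A Sketch Proof of Theorem \ref{thm:LDP}}

\step{1. One added particle}
The Dirichlet form of the process is $s_N\bE[\nabla_Nu\cdot S\nabla_Nu]$. Thus the function $x\mapsto u_x(\eta)$ is regular, although $x\mapsto\eta(x)$ need not be. The mean of $u_x^2$ is the mean of $g(\eta(x))$ under $u^2\Pi^N$. One application of the Sobolev inequality in $x$, at fixed $\eta$, therefore gives Theorem \ref{thm:int}.

\step{2. Probabilities of tubes}
We penalise the process for leaving a thin tube around a fixed path $\rho$, and estimate a weighted $L^2$-norm of its density. The growth rate of this norm is a static variational problem in which the limiting profile is deterministic. Theorem \ref{thm:two} bounds it by a homogenisation problem. Because the profile is known, the correctors may depend on $(t,x)$ instead of the local particle density. A saddle point of the homogenisation problem gives the upper bound.

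\step{3. A tilt adapted to all densities}
The usual lower bound requires uniqueness for a tilted hydrodynamic equation, which is problematic because $a$ is only known to be continuous. We build the tilt from a corrector, a constant flux and closed loops in configuration space. Loops are orthogonal to correctors at every density. For this tilt the estimate of Step 2 becomes a Gronwall inequality for the relative entropy, and the tilted process follows a prescribed smooth path. An $L^1$-stability estimate then extends the lower bound to all paths.

\subsection{Organisation of the Paper}
Section \ref{sec:prelim} contains the definitions. Section \ref{sec:int} proves Theorem \ref{thm:int}, and Section \ref{sec:ET} proves exponential tightness. Section \ref{sec:closed} characterises closed forms, and Section \ref{sec:two} proves Theorem \ref{thm:two}. Theorem \ref{thm:LDP} and Corollary \ref{cor:hydro} are proved in Section \ref{sec:LDP}. Appendix \ref{app} contains the deterministic facts about \eqref{sk}.

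\subsection{Literature Review and Discussion}

\subsubsection{Gradient Systems}
The standard method is that of \cite{KOV,BKL,KL}. Matching bounds for zero-range processes rest on the theory of the skeleton equation of Fehrman and Gess \cite{FG}, extended in \cite{FGH}. Superlinear rates were treated in \cite{GH1} when $\chi_N$ vanishes sufficiently fast, and in \cite{GH2} for every $\chi_N\to0$; the latter is our starting point. The principle that the entropy dissipation should supply the missing integrability comes from these works. Unbounded mobility can also produce pathological large deviations \cite{Hey}.

\subsubsection{Non-Gradient Systems}
The non-gradient method is due to Varadhan \cite{V} and Quastel \cite{Q1}. Hydrodynamic limits for non-reversible mean-zero exclusion processes were obtained in \cite{Xu,Ko}. Large deviations are known for a Ginzburg--Landau model \cite{Q2}, for coloured exclusion \cite{QRV} and for weakly driven Kawasaki dynamics \cite{BFG}. These models are reversible up to a weak field and have bounded diffusivity. Quantitative homogenisation for reversible systems is developed in \cite{GGM,FGW}.

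\subsubsection{Methods}
Proposition \ref{prop:closed} is a version of Varadhan's decomposition of closed forms, and its proof follows his scheme \cite{V,KL}. As in the work of Bannai and Sasada \cite{BS} on finite state spaces, it needs only a mean-field spectral gap. Theorem \ref{thm:two} is modelled on two-scale convergence \cite{Al}. The weighted $L^2$-estimate is Davies' method \cite{Da}, and the saddle point is that of non-symmetric homogenisation \cite{FP}. The Gronwall argument is related to the relative entropy method with corrected local equilibria \cite{Y,FUY}. The appendix follows the strategy of \cite{FG}: renormalisation, followed by $L^1$-stability.

\subsubsection{Scope}
We use that the invariant measures are products and that the kernel is bounded and elliptic, so kinetically constrained models are not covered. Degeneracy enters through $g$ when $\chi=0$. In that regime the correctors vanish in the limit and $a$ is explicit.

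\section{Preliminaries}\label{sec:prelim}

Constants $c,C$ may change from line to line, and $N$ is always taken sufficiently large. Configurations are regarded as periodic elements of $\Omega$, where $\Omega:=\N^{\Z^d}$ if $\chi=1$ and $\Omega:=[0,\infty)^{\Z^d}$ if $\chi=0$.

\subsection{Equilibrium Measures}
For $z\ge0$ let $\mu^N_z$ be the probability measure on $\chi_N\N$ with $\mu^N_z(\chi_Nk)\propto z^k/\prod_{i=1}^kg(\chi_Ni)$. It satisfies
\begin{equation}\label{ibp}
\mu^N_z[g(\eta)F(\eta)]=z\,\mu^N_z[F(\eta+\chi_N)].
\end{equation}
If $\chi=1$, let $\varphi$ be the inverse of the increasing bijection $z\mapsto\mu_z[\eta]$ of $[0,\infty)$, and let $\nu_r$ be the product measure on $\Omega$ with marginals $\mu_{\varphi(r)}$. If $\chi=0$, let $\varphi:=g$ and let $\nu_r$ be the point mass at the constant configuration $r$. We put $\Pi^N:=\bigotimes_x\mu^N_1$ and $\Pi^N_\gamma:=\bigotimes_x\mu^N_{\varphi(\gamma(x/N))}$.

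\begin{lemma}\label{lem:phi}
The function $\varphi$ is smooth on $(0,\infty)$, and $\varphi'(r)\asymp\chi+r^{\alpha-1}$. Locally uniformly in $h\in\R$,
\[
\chi_N\log\mu^N_1[e^{h\eta/\chi_N}]\to P(h):=\int_0^h\varphi^{-1}(e^s)\,ds .
\]
\end{lemma}

\begin{proof}
By \eqref{ibp}, under $\mu_z^N$ the variable $g(\eta)$ has mean $z$ and covariance $\chi_Nz$ with $\eta$. By (H2) and Jensen's inequality,
\[
\operatorname{Var}g(\eta)=z\,\mu_z^N[g(\eta+\chi_N)-g(\eta)]\le C\chi_Nz(1+z)^{1-1/\alpha}.
\]
If $\chi=0$, it follows that $\mu^N_z[\eta]\to g^{-1}(z)$, locally boundedly in $z$. The derivative of $\chi_N\log\mu^N_1[e^{h\eta/\chi_N}]$ is $\mu^N_{e^h}[\eta]$, so the last claim holds in both regimes.

It remains to bound $\varphi'$ when $\chi=1$. With $z=\varphi(r)$ we have $\varphi'(r)=z/\operatorname{Var}\eta$. The increments of $g$ on $\N$ are bounded below, so $z=\operatorname{Cov}(\eta,g(\eta))\ge c\operatorname{Var}\eta$. Also $z=\mu_z[(\eta-r)(g(\eta)-g(r))]\ge cr^{\alpha-1}\operatorname{Var}\eta$. This gives the lower bound. Cauchy--Schwarz gives $z^2\le\operatorname{Var}\eta\operatorname{Var}g(\eta)$, that is, $\varphi'\le C(1+\varphi)^{1-1/\alpha}$. Integrating this inequality gives the upper bound.
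\end{proof}

For a finite measure $\pi$ on $\T$ define
\begin{gather*}
\cH(\pi):=\sup_{h\in C(\T)}\Big\{\langle h,\pi\rangle-\int P(h)\Big\},\qquad
\cA_\gamma(\pi):=\langle\log\varphi(\gamma),\pi\rangle-\int P(\log\varphi(\gamma)),
\end{gather*}
and $\cH(\pi|\gamma):=\cH(\pi)-\cA_\gamma(\pi)$. By convex duality, $\cH(\pi)=\infty$ unless $\pi=\rho\,dx$, and then
\[
\cH(\rho)=\int_{\T}\int_{\varphi^{-1}(1)}^{\rho(x)}\log\varphi(r)\,dr\,dx,\qquad
\cH(\rho|\gamma)=\int_{\T}\int_{\gamma(x)}^{\rho(x)}\log\frac{\varphi(r)}{\varphi(\gamma(x))}\,dr\,dx.
\]
We identify absolutely continuous measures with their densities.

\subsection{Topology of the Large Deviation Principle}
Let $(H_k)_{k\ge1}$ be smooth and dense in $C(\T)$, with $H_1=1$. Weak convergence of finite nonnegative measures is metrised by $\dist(\pi,\pi'):=\sum_k2^{-k}(1\wedge|\langle H_k,\pi-\pi'\rangle|)$. Let $\mathbb D$ be the corresponding Skorokhod space on $[0,T]$. For a continuous path $\rho$ define the \emph{tube}
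\[
\cT_t(\rho,\delta):=\Big\{\sup_{s\le t}\dist(\pi^N_s,\rho_s)<\delta\Big\}.
\]
Uniform balls form a neighbourhood basis in $\mathbb D$ at each continuous path. Lemma \ref{lem:phi} and Chebyshev's inequality give
\begin{equation}\label{static}
\frac{d\Pi^N_\gamma}{d\Pi^N}=e^{s_N(\cA_\gamma(\pi^N)+o(1))},\qquad
\lim_{\delta\to0}\limsup_N\frac1{s_N}\log\Pi^N\big(\dist(\pi^N,\pi)<\delta\big)\le-\cH(\pi),
\end{equation}
with a deterministic $o(1)$, and
\begin{equation}\label{mass}
\lim_{b\to\infty}\limsup_Ns_N^{-1}\log\Pi^N_\gamma(X_N\setminus X_{N,b})=-\infty.
\end{equation}
The class $\cR$ consists of the continuous paths which have a density for almost every $t$, with $m(\rho)\in L^2([0,T],H^1(\T))$. On $\cR$ we have $\nabla\varphi(\rho)=2m(\rho)\nabla m(\rho)\in L^1$. Put
\[
\mathsf L_t(H,\rho):=\langle H_t,\rho_t\rangle-\langle H_0,\rho_0\rangle-\int_0^t\langle\partial_sH_s,\rho_s\rangle\,ds.
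\]
An equation $\partial_t\rho+\nabla\cdot j=0$, such as \eqref{sk}, means that $\mathsf L_T(H,\rho)=\iint j\cdot\nabla H$ for all smooth $H$. By continuity of $\rho$, the same identity then holds on every $[0,t]$.

\subsection{Correctors and the Effective Matrix}\label{sec:forms}
For $p\in\R^d$ define $\ell_p,\ell^p\in\V$ by $(\ell_p)_y:=p\cdot y$ and $\ell^p\cdot\xi:=\sum_ip_i\xi_{e_i}$, so that $\ell^q\cdot\ell_p=q\cdot p$. If $\chi=1$ and $F$ is local, put
\[
D_xF(\eta):=F(\eta^{+x})-F(\eta),\qquad (\dd F)_y:=\sum_{x\in\Z^d}(D_y-D_0)(F\circ\tau_x).
\]
The sum is finite, and $\nu_r[\dd F]=0$ for every $r$ by telescoping. If $\chi=0$, put $\dd F:=0$. For $r>0$, let $\cP_r$ be the closure of the set of all $\dd F$ in $L^2(\nu_r;\V)$.

By the Lax--Milgram lemma there are unique $w_p,w_p^*\in\ell_p+\cP_r$ with $Aw_p\perp\cP_r$ and $A^{\mathsf T}w^*_p\perp\cP_r$. Define
\[
q\cdot\hat a(r)p:=\nu_r[\ell_q\cdot Aw_p],\qquad a:=\tfrac12(\hat a+\hat a^{\mathsf T}).
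\]
The value at $r=0$ plays no role, and we set $\hat a(0):=\mathrm{Id}$. From the definition,
\begin{equation}\label{ahat}
\nu_r[\xi\cdot Aw_p]=q\cdot\hat a(r)p\quad\text{for all }\xi\in\ell_q+\cP_r,\qquad \nu_r[w_q\cdot Sw_p]=q\cdot a(r)p .
\end{equation}
Since $\nu_r[w_p]=\ell_p$, we have $a\ge c_0\mathrm{Id}$, and $\hat a$ is bounded. In the reversible case $A=S$ this is the usual variational formula $p\cdot a(r)p=\inf_F\nu_r[(\ell_p+\dd F)\cdot S(\ell_p+\dd F)]$.

A \emph{test field} is a finite sum $\sum_kh_k(t,x)\Theta_k(\eta)$, with $h_k$ continuous on $[0,T]\times\T$ and $\Theta_k$ local and $\V$-valued. A \emph{test function} is the scalar analogue. A test field is \emph{exact} if each $h_k$ is smooth and each $\Theta_k=\dd F_k$. In static statements there is no variable $t$. Inside $\bE$, all such objects are evaluated at $(t,x/N,\tau_x\eta)$.

For a profile $\rho$ with $\varphi(\rho)\in L^1(\T)$ put
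\[
\langle\Psi\rangle_\rho:=\int_{\T}\varphi(\rho(x))\,\nu_{\rho(x)}[\Psi(x,\cdot)]\,dx,
\]
and let $\HH[\rho]$ be the Hilbert space of measurable $\xi:\T\times\Omega\to\V$ with $\langle|\xi|^2\rangle_\rho<\infty$. For a path $\rho$ we use the same symbol, with an additional integral over time. If $m(\rho)\in H^1$, we call $\xi\in\HH[\rho]$ \emph{admissible} when
\[
\xi(x,\cdot)\in\ell_{p(x)}+\cP_{\rho(x)}\quad\text{for a.e. $x$ with $\rho(x)>0$},\qquad p:=\nabla m(\rho)/m(\rho).
\]

\subsection{Dirichlet Form and Tilted Processes}
Given a test field $\vartheta$, the \emph{tilted process} is obtained by replacing $c_{yy'}$ in \eqref{rates} with $c_{yy'}(1+N^{-1}(\vartheta_{y'}-\vartheta_y))$, where $\vartheta$ is evaluated at $(t,x/N,\tau_x\eta^{-(x+y)})$. We write $L_t^\vartheta$ for its generator and $\PP^\vartheta_\gamma$ for its law. The original process is the case $\vartheta=0$. Mass is conserved, so each finite set $X_{N,b}$ is invariant.

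The balance condition gives $\sum c_{yy'}(\zeta_y-\zeta_{y'})=0$ and $\xi\cdot S\zeta=\frac12\sum c_{yy'}(\xi_{y'}-\xi_y)(\zeta_{y'}-\zeta_y)$. The first identity and \eqref{ibp} show that, for finitely supported $F,F'$,
\begin{equation}\label{form}
\begin{split}
s_N^{-1}\E_\Pi[F'L_t^\vartheta F]={}&-\bE[\nabla_NF'\cdot A\nabla_NF]\\
&+\bE\sum_{y,y'}c_{yy'}(\vartheta_{y'}-\vartheta_y)F'_{x+y}\big((\nabla_NF)_{y'}-(\nabla_NF)_y\big).
\end{split}
\end{equation}
The instantaneous cost of the tilt is
\[
\cC_t(\eta):=\frac1{2N^d}\sum_x\sum_{y,y'}g(\eta(x+y))\big[c_{yy'}(\vartheta_{y'}-\vartheta_y)^2\big]\big(t,x/N,\tau_x\eta^{-(x+y)}\big).
\]

\section{Large Deviation Integrability Estimate}\label{sec:int}

Fix $\kappa$ as in Theorem \ref{thm:int}.

\begin{lemma}\label{lem:int}
For all $b,\eps>0$ there are constants such that, for all $N$ and $u\in\cU_{N,b}$,
\[
\bE[u^2\eta(x)^{\alpha+\kappa}]\le C_b(1+\dN(u)),\qquad \bE[u_x^2]\le\eps\,\dN(u)+C_{b,\eps}.
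\]
\end{lemma}

\begin{proof}
Fix $\eta$. The function $x\mapsto u_x(\eta)$ vanishes unless $\eta\in X_{N,b}$. The embedding $H^1(\T)\subset L^{2/(1-\kappa)}(\T)$ holds on the discrete torus uniformly in $N$, by piecewise affine interpolation. With normalised $\ell^p$-norms, H\"older's inequality therefore gives
\[
N^{-d}\sum_xu_x^2(1+\eta(x))^\kappa\le(1+b)^\kappa\|u_\cdot(\eta)\|^2_{\ell^{2/(1-\kappa)}}\le C_bN^{-d}\sum_x\big(|\nabla_Nu|^2+u_x^2\big).
\]
Hence the finite quantity $M:=\bE[u_x^2(1+\eta(x))^\kappa]$ is at most $C_b(\dN(u)+\bE[u_x^2])$. By \eqref{ibp}, $\E_\Pi[u_x^21(\eta(x)\le K)]\le g(K+1)$, and so
\[
\bE[u_x^2]\le g(K+1)+K^{-\kappa}M.
\]
Taking $K$ large gives the second claim, and then $M\le C_b(1+\dN(u))$. Finally \eqref{ibp} gives $\bE[u^2g(\eta(x))\eta(x)^\kappa]\le M$, which is the first claim.
\end{proof}

The same use of H\"older's and Sobolev's inequalities on $\T$ shows that for $b,\eps>0$ there is $K$ such that
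\begin{equation}\label{interp}
\|f\|_{L^2}^2\le\eps\|\nabla f\|_{L^2}^2+2\int_{\{\rho\le K\}}f^2\qquad\text{whenever }f\in H^1(\T),\ \|\rho\|_{L^1}\le b .
\end{equation}

We use the Feynman--Kac formula in a weighted form. Let $V_t$ and $U_t$ be functions on $X_{N,b}$, respectively continuous and $C^1$ in $t$. Start the tilted process from $f_0\Pi^N$, with $f_0\ge0$ supported on $X_{N,b}$, and weight its paths by $\exp\int_0^tV_s(\eta_s)ds$. The density $f_t$ of the resulting measure at time $t$ solves $\partial_tf=(L^\vartheta_t)^*f+V_tf$. With $u:=f_te^{U_t}/\|f_te^{U_t}\|\in\cU_{N,b}$, it follows that
\begin{equation}\label{FK}
\frac{d}{dt}\log\|f_te^{U_t}\|=\E_\Pi\big[ue^{-U_t}L_t^\vartheta(ue^{U_t})\big]+\E_\Pi\big[u^2(V_t+\partial_tU_t)\big].
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:int}]
Take $\vartheta=0$, $U=0$, $V=\beta s_NN^{-d}\sum_x\eta(x)^{\alpha+\kappa}$ and $f_0=1_{X_{N,b}}d\Pi^N_\gamma/d\Pi^N$. By \eqref{static}, $\|f_0\|\le e^{Cs_N}$. By \eqref{form} and Lemma \ref{lem:int}, the right-hand side of \eqref{FK} is at most $s_N(-c_0\dN(u)+\beta C_b(1+\dN(u)))$, which is at most $Cs_N$ for small $\beta$. The expectation in the theorem is $\E_\Pi[f_T]\le\|f_T\|$.
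\end{proof}

We next choose the weights. Let $H$ be smooth and let $\zeta=\ell_{\nabla H}+\sum_kh_k\,\dd F_k$, where the sum is an exact test field. Put
\begin{equation}\label{U}
U_t(\eta):=s_N\langle H_t,\pi^N\rangle+\frac{\chi}{N}\sum_k\sum_xh_k(t,x/N)F_k(\tau_x\eta).
\end{equation}
The second term and its time derivative are $O(s_N/N)$. For $\theta\in\{0,1\}$ define
\begin{gather*}
\cE^N_t(u):=s_N^{-1}\E_\Pi\big[ue^{-U_t}L_t^\vartheta(ue^{U_t})\big]+\theta\,\E_\Pi[u^2\cC_t],\\
Q_\theta(\xi,\zeta,\vartheta):=(\xi-\zeta)\cdot A(\xi+\zeta)-2\vartheta\cdot S(\xi+\zeta)-\theta\,\vartheta\cdot S\vartheta .
\end{gather*}

\begin{lemma}\label{lem:energy}
Uniformly in $t\le T$ and $u\in\cU_{N,b}$,
\[
\cE^N_t(u)=-\bE\big[Q_\theta(\nabla_Nu,u_x\zeta,u_x\vartheta)\big]+O(N^{-1})(1+\dN(u))\le C-\tfrac{c_0}2\dN(u).
\]
The constants depend on $b$, $\vartheta$ and the data in \eqref{U}.
\end{lemma}

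\begin{proof}
Uniformly in $\eta$, we have $U_t(\eta^{+(x+y)})-U_t(\eta^{+x})=N^{-1}\zeta_y+O(N^{-2})$. Also $u_{x+y}=u_x+N^{-1}(\nabla_Nu)_y$. Therefore
\[
e^{\mp U_t(\eta^{+x})}\nabla_N(ue^{\pm U_t})=\nabla_Nu\pm u_x\zeta+O(N^{-1})(u_x+|\nabla_Nu|).
\]
Insert this in \eqref{form}, and note that $\E_\Pi[u^2\cC_t]=\frac12\bE\sum_{y,y'}c_{yy'}(\vartheta_{y'}-\vartheta_y)^2u_{x+y}^2$ by \eqref{ibp}. This gives the expansion with error $O(N^{-1})(\bE[u_x^2]+\dN(u))$. Moreover $Q_\theta(\nabla_Nu,u_x\zeta,u_x\vartheta)\ge\frac34c_0|\nabla_Nu|^2-Cu_x^2$. Both claims now follow from Lemma \ref{lem:int}.
\end{proof}

\section{Exponential Tightness}\label{sec:ET}

\begin{proposition}\label{prop:ET}
Let $\vartheta$ be a test field and $z<\infty$. There is a compact set $\cK$ of continuous paths such that, for every $\delta>0$,
\[
\limsup_N\frac1{s_N}\log\PP^\vartheta_\gamma\Big(\inf_{\rho\in\cK}\sup_{t\le T}\dist(\pi^N_t,\rho_t)\ge\delta\Big)\le-z.
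\]
\end{proposition}

\begin{proof}
By \eqref{mass} we may fix $b$ and work on the event $\{\eta_0\in X_{N,b}\}$. Let $f_s$ be the density of the law of $\eta_s$ on this event. By \eqref{FK} and Lemma \ref{lem:energy} with $U=V=0$, we have $\|f_s\|\le e^{Cs_N}$ for $s\le T$. Now take $U=\pm\lambda s_N\langle H_k,\pi^N\rangle$, and apply \eqref{FK} on $[s,t]$ with initial density $f_se^{-U}$. This gives
\[
\E^\vartheta_\gamma\big[e^{U(\eta_t)-U(\eta_s)}1(\eta_0\in X_{N,b})\big]\le\exp\big(s_N(C+C_{\lambda,k}(t-s))\big),
\]
where $C$ does not depend on $\lambda$. Given $k,l\ge1$, choose $\lambda$ large and then $\delta_{kl}>0$ small. For each pair with $|t-s|\le2\delta_{kl}$, the event $|\langle H_k,\pi^N_t-\pi^N_s\rangle|>1/(3l)$ then has probability at most $e^{-(z+1)s_N}$.

The total jump rate on $X_{N,b}$ is at most $s_N^{C}$. Take a time grid of spacing $s_N^{-C}$. The number of jumps in each of its intervals is dominated by a Poisson variable of mean one, and each jump changes $\langle H_k,\pi^N\rangle$ by $O(1/(Ns_N))$. An oscillation of size $1/(3l)$ within one interval thus has probability at most $Ce^{-cNs_N}$. By a union bound over the grid, the estimate
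\begin{equation}\label{modulus}
\sup_{|t-s|\le\delta_{kl}}|\langle H_k,\pi^N_t-\pi^N_s\rangle|\le1/l
\end{equation}
fails with probability at most $e^{-zs_N}$ for large $N$. Let $\cK$ be the set of paths of mass at most $b$ which satisfy \eqref{modulus} for all $k,l$. By the Arzel\`a--Ascoli argument, $\cK$ is compact, and every path of mass at most $b$ satisfying \eqref{modulus} for $k,l\le n$ is uniformly within $\delta/2$ of $\cK$ once $n$ is large.
\end{proof}

\section{Closed Forms}\label{sec:closed}

Suppose first that $\chi=1$, and let $B\subset\Z^d$ be a finite box. A triple $(\sigma,x,y)$ with $\sigma\in\N^B$, $y\in\Lambda\setminus\{0\}$ and $x,x+y\in B$ defines an edge from $\sigma^{+x}$ to $\sigma^{+(x+y)}$. A \emph{loop} is a closed path in the resulting graph on $\N^B$. It traverses edges $(\sigma_i,x_i,y_i)$ with orientations $\varepsilon_i=\pm1$, and all the $\sigma_i$ have the same number of particles. To a loop we attach the local field
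\begin{equation}\label{loop}
J(\eta):=\sum_i\varepsilon_i\,\frac{1\big((\tau_{-x_i}\eta)|_B=\sigma_i\big)}{\mu_1^{\otimes B}(\sigma_i)}\,1_{y_i}\in\V .
\end{equation}
Let $\cL$ be the linear span of these fields, over all boxes and loops. If $\chi=0$, let $\cL$ be the space of constant $J\in\V$ orthogonal to all $\ell_p$. In both cases $\cL$ does not depend on the density.

\begin{proposition}\label{prop:closed}
For every $r>0$, the orthogonal complement of $\cL$ in $L^2(\nu_r;\V)$ is $\{\ell_p:p\in\R^d\}\oplus\cP_r$.
\end{proposition}

\begin{proof}
Only $\chi=1$ needs an argument. Write $\nu=\nu_r$, let $\|\cdot\|_2$ be the norm of $L^2(\nu)$, and let $\cF_B$ be generated by $\eta|_B$.

\step{1. Potentials}
The ratio $\nu(\eta|_B=\sigma)/\mu_1^{\otimes B}(\sigma)$ depends only on the number of particles in $\sigma$. So for $J$ as in \eqref{loop}, $\nu[J\cdot\xi]$ is a positive multiple of $\sum_i\varepsilon_i\,\nu[\xi_{y_i}\circ\tau_{x_i}\mid\eta|_B=\sigma_i]$. Hence $\xi\perp\cL$ if and only if for every box $B$ there is $F_B:\N^B\to\R$ with
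\begin{equation}\label{potential}
\nu[\xi_y\circ\tau_x|\cF_B]=(D_{x+y}-D_x)F_B\qquad\text{whenever }y\in\Lambda\text{ and }x,x+y\in B.
\end{equation}
For $\xi=\ell_p$ take $F_B=\sum_{x\in B}(p\cdot x)\eta(x)$. For $\xi=\dd F$ take $F_B=\sum_x\nu[F\circ\tau_x|\cF_B]$, summed over the translates which depend on $\eta|_B$. This proves one inclusion.

For the other, let $\xi\perp\cL$. After subtracting some $\ell_p$ we may assume that $\nu[\xi_{e_i}]=0$ for all $i$, and we must show that $\xi\in\cP_r$. Let $\Xi(x,x')$ be the signed sum of the translates of the $\xi_{e_i}$ along a nearest-neighbour path from $x$ to $x'$. By \eqref{potential} and martingale convergence, it does not depend on the path. Thus
\[
\nu[\Xi(x,x')|\cF_B]=(D_{x'}-D_x)F_B,\qquad x,x'\in B.
\]
Let $B_n:=\{-n,\dots,n\}^d$. Using paths made of $d$ straight segments, the mean ergodic theorem gives
\begin{equation}\label{sublinear}
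\max_{x,x'\in B_{2n}}\|\Xi(x,x')\|_2=o(n).
\end{equation}

\step{2. A mean-field spectral gap}
If $F:\N^B\to\R$ has conditional mean zero given the number of particles, then
\begin{equation}\label{gap}
\|F\|_2^2\le\frac{C_r}{|B|}\sum_{x,x'\in B}\|(D_{x'}-D_x)F\|_2^2 .
\end{equation}
Gaps of this kind are well known, see \cite{BCDP}; we recall a coupling proof. Consider the reversible chain in which each $x\in B$ sends a particle to a uniform site of $B$ at rate $g(\eta(x))$. Its Dirichlet form is $\frac{\varphi(r)}{2|B|}\sum_{x,x'}\|(D_{x'}-D_x)F\|_2^2$. Couple the copies started at $\sigma^{+x}$ and $\sigma^{+x'}$ so that the particles of $\sigma$ move identically. Each extra particle jumps at rate at least $c_1:=\inf_{k\in\N}(g(k+1)-g(k))>0$, so at rate $c_1$ we may send both to the same site, after which the copies agree. The semigroup therefore contracts $\max|F(\sigma^{+x})-F(\sigma^{+x'})|$ by $e^{-c_1t}$, for each fixed number of particles. Applied to eigenfunctions, this shows that the gap is at least $c_1$, which is \eqref{gap}.

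\step{3. Approximation by exact forms}
Let $F:=F_{B_{2n}}$, normalised to have conditional mean zero given the number of particles. By \eqref{sublinear} and \eqref{gap}, $\|F\|_2=o(n^{1+d/2})$. Put $F^n:=\nu[F|\cF_{B_n}]$. For $x\in B_n$ and $x'\in B_{2n}\setminus B_n$, \eqref{ibp} gives
\[
D_xF^n=\nu[\Xi(x',x)|\cF_{B_n}]+\nu\Big[F\Big(\frac{g(\eta(x'))}{\varphi(r)}-1\Big)\Big|\cF_{B_n}\Big].
\]
Average over $x'$. The variables $g(\eta(x'))/\varphi(r)-1$ are centred, independent, and independent of $\cF_{B_n}$. By conditional Cauchy--Schwarz, the averaged last term has norm at most $C_rn^{-d/2}\|F\|_2$. Hence $\max_x\|D_xF^n\|_2=o(n)$.

Now $(\dd F^n)_y=\sum_x[(D_{x+y}-D_x)F^n]\circ\tau_{-x}$. If $x,x+y\in B_n$, the summand is $\nu[\xi_y|\cF_{B_n-x}]$. There are $O(n^{d-1})$ other nonzero summands, each of norm $o(n)$. By martingale convergence, $|B_n|^{-1}\dd F^n\to\xi$ in $L^2(\nu)$. Finally, truncating $F^n$ at $\pm K$ does not increase $|D_xF^n|$, so $\dd F^n\in\cP_r$ by dominated convergence. Thus $\xi\in\cP_r$.
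\end{proof}

We shall also use the dual statement, which follows by taking orthogonal complements:
\begin{equation}\label{dual}
\text{if $\Theta\perp\cP_r$ and $\nu_r[\Theta\cdot\ell_p]=v\cdot p$ for all $p$, then $\Theta-\ell^v$ lies in the $L^2(\nu_r)$-closure of $\cL$.}
\end{equation}

\begin{lemma}\label{lem:cont}
The matrix $\hat a$ is continuous on $(0,\infty)$. If $m(\rho)\in H^1(\T)$, then $(\hat a-a)(\rho)\nabla\varphi(\rho)$ is divergence-free.
\end{lemma}

\begin{proof}
Fix $r_0>0$, $p$ and $\eps>0$. By \eqref{dual} for $\Theta=Aw_p$, there are $\zeta=\ell_p+\dd F$, $v\in\R^d$ and $J\in\cL$ with $\nu_r|A\zeta-\ell^v-J|^2<\eps^2$ at $r=r_0$. The integrand is local, so the inequality persists for $r$ near $r_0$. For such $r$, the fields $\ell^v$, $J$ and $Aw_p$ are orthogonal to $\zeta-w_p\in\cP_r$. Ellipticity then gives $\|\zeta-w_p\|_{L^2(\nu_r)}\le\eps/c_0$. So near $r_0$, the function $q\cdot\hat a(r)p$ is within $C|q|\eps$ of the continuous function $\nu_r[\ell_q\cdot A\zeta]$.

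For the second claim, let $K(z):=\int_0^z(\hat a-a)(\varphi^{-1}(z'))\,dz'$, which is Lipschitz and antisymmetric. The $i$-th component of the field is $\sum_j\partial_j[K_{ij}(\varphi(\rho))]$, and its divergence vanishes by antisymmetry.
\end{proof}

\begin{lemma}\label{lem:fibre}
Let $\rho$ be a profile or a path with $\varphi(\rho)\in L^1$. An element of $\HH[\rho]$ is a limit of exact test fields if and only if it lies in $\cP_{\rho(t,x)}$ at almost every point with $\rho>0$. Similarly, it is a limit of test fields with all $\Theta_k\in\cL$ if and only if it lies in the closure of $\cL$ at almost every such point.
\end{lemma}

\begin{proof}
The pointwise condition defines a closed subspace which contains the test fields in question. The countably many $\dd F$, with $F$ the indicator of a cylinder set, span a dense subspace of every $\cP_r$. So an element orthogonal to all exact test fields is orthogonal to $\cP_{\rho(t,x)}$ almost everywhere. If it also satisfies the pointwise condition, it is zero. The space $\cL$ is countably generated, and the same argument applies.
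\end{proof}

In particular, corrector problems with data depending on $(t,x)$ can be solved measurably, by applying the Lax--Milgram lemma in $\HH[\rho]$.

\section{Two-Scale Compactness}\label{sec:two}

\begin{proof}[Proof of Theorem \ref{thm:two}]
\step{1. Two distant windows}
Let $\eta$ have law $u^2\Pi^N$, let $X$ be an independent uniform point of $\T$, and put $x:=\lfloor NX\rfloor$. By Lemma \ref{lem:int}, $\eta(x)$ is bounded in $L^{\alpha+\kappa}$. Hence $\eta(x)$ and $g(\eta(x))$ are uniformly integrable, and $\pi$ has a density $\rho\in L^{\alpha+\kappa}$.

For fixed $\eps>0$, the average of $\eta$ over the box of radius $\eps N$ around $x$ converges in $L^1$ to the average of $\rho$ over $X+[-\eps,\eps]^d$. We may therefore choose $\eps_N\to0$ with $\eps_NN\to\infty$, such that the average $\bar\eta$ over the box of radius $\eps_NN$ satisfies
\begin{equation}\label{macro}
E|\bar\eta-\rho(X)|\to0.
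\end{equation}
Let $Z$ be independent and uniform on $\{|Z|_\infty\le\eps_NN\}$. Along a subsequence, $(X,\tau_x\eta,\tau_{x+Z}\eta)$ converges in law to some $(X,\omega)$. Here $\omega=(\omega',\omega'')$ is indexed by two disjoint copies of $\Z^d$.

Fix two indices $i,j$, and let $x_i,x_j$ be the corresponding random sites. Summing along a lattice path, the mean of $(u_{x_i}-u_{x_j})^2$ under $\Pi^N$ is at most $C\eps_N^2\dN(u)$. Since $\bE[u_x^2]$ is bounded, $u_{x_i}^2-u_{x_j}^2\to0$ in $L^1$. Multiply by a bounded continuous function $\Psi$ of $X$ and of finitely many coordinates in the two windows, and use \eqref{ibp}. These coordinates occupy distinct sites with probability tending to one. By uniform integrability,
\begin{equation}\label{mecke}
E[g(\omega_i)\Psi(X,\omega-\chi1_i)]=E[g(\omega_j)\Psi(X,\omega-\chi1_j)].
\end{equation}
This is an equality of finite measures, so it holds for all bounded measurable $\Psi$.

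\step{2. Local equilibrium}
If $\chi=0$, then \eqref{mecke} says that $g(\omega_i)=g(\omega_j)$ almost surely, so $\omega$ is constant.

Let $\chi=1$. For a configuration $\sigma$ on finitely many indices, \eqref{mecke} shows that its conditional probability given $X$, multiplied by $\prod_i\prod_{k\le\sigma_i}g(k)$, depends only on $\sum_i\sigma_i$. So $\omega$ is exchangeable given $X$. By de Finetti's theorem its coordinates are i.i.d.\ given $(X,\mathsf q)$, where $\mathsf q$ is their limiting empirical law. Removing a particle does not change $\mathsf q$, so \eqref{mecke} gives
\[
g(k+1)\mathsf q(k+1)\mathsf q(l)=g(l+1)\mathsf q(l+1)\mathsf q(k)\qquad\text{for all }k,l\in\N,\text{ almost surely}.
\]
Choosing $l$ with $\mathsf q(l)>0$ shows that $\mathsf q=\mu_z$ for some $z\ge0$.

In both cases there is a function $R$ of $\omega'$ such that, given $(X,R)$, the two windows are independent with law $\nu_R$. If $\Psi$ is a bounded continuous function of $X$ and the first window, averaging over $Z$ and using \eqref{macro} gives $E[\Psi\omega''_0]=E[\Psi\rho(X)]$. Hence $R=E[\omega''_0|X,\omega']=\rho(X)$. For a test function $\Psi$, we conclude from \eqref{ibp} that
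\[
\bE[u_x^2\Psi]\to E[g(\omega'_0)\Psi(X,\omega'-\chi1_0)]=\langle\Psi\rangle_\rho .
\]

\step{3. The weak limit}
By Cauchy--Schwarz and Step 2, every test field satisfies
\[
\limsup_N|\bE[u_x\nabla_Nu\cdot\Theta]|\le C\langle|\Theta|^2\rangle_\rho^{1/2}.
\]
Test fields are dense in the separable space $\HH[\rho]$. A diagonal argument and the Riesz theorem give $\xi\in\HH[\rho]$ satisfying the second limit in \eqref{two}. For the third, pass to the limit in
\[
\nabla_Nu\cdot S\nabla_Nu\ge2u_x\nabla_Nu\cdot S\Theta-u_x^2\,\Theta\cdot S\Theta,
\]
and then let $\Theta\to\xi$.

\step{4. Admissibility}
We have $2u_x(\nabla_Nu)_y=N(u_{x+y}^2-u_x^2)-N^{-1}(\nabla_Nu)_y^2$. Thus $\bE[\nabla_N(u^2)\cdot\Theta]\to2\langle\xi\cdot\Theta\rangle_\rho$, and $\bE|\nabla_N(u^2)|$ is bounded. Take $\Theta=h1_y$ with $h$ smooth, and sum by parts. By Step 2,
\[
y\cdot\nabla\varphi(\rho)=2\varphi(\rho)\,\nu_\rho[\xi_y]
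\]
in the sense of distributions. So $\nu_\rho[\xi]=\ell_p$ on $\{\rho>0\}$, where $\nabla\varphi(\rho)=2\varphi(\rho)p$ and $\int\varphi(\rho)|p|^2<\infty$. Differentiating $(\varphi(\rho)+\delta)^{1/2}$ and letting $\delta\to0$ shows that $m(\rho)\in H^1$ and $\nabla m(\rho)=m(\rho)p$. This completes the proof if $\chi=0$.

If $\chi=1$, take $\Theta=hJ$ with $J$ as in \eqref{loop}. In the $i$-th term substitute $x+x_i$ for $x$, and then replace $h((x+x_i)/N)$ by $h(x/N)$, at a cost $O(N^{-1})\bE|\nabla_N(u^2)|$. With $f_x(\sigma):=\E_\Pi[u^2\mid(\tau_x\eta)|_B=\sigma]$, this leaves
\[
N^{1-d}\sum_xh(x/N)\sum_i\varepsilon_i\big(f_x(\sigma_i^{+(x_i+y_i)})-f_x(\sigma_i^{+x_i})\big).
\]
The inner sum telescopes to zero around the loop. There are countably many loops, so $\xi(x,\cdot)\perp\cL$ for almost every $x$ with $\rho(x)>0$. By Proposition \ref{prop:closed}, $\xi$ is admissible.
\end{proof}

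\section{The Large Deviation Principle}\label{sec:LDP}

\subsection{Probabilities of Tubes}
Both bounds follow from one estimate. Fix a continuous path $\rho$, a test field $\vartheta$, a number $\theta\in\{0,1\}$, and $H,\zeta$ as in \eqref{U}. If $\rho_s$ has a density with $m(\rho_s)\in H^1$, put
\[
\cG_s:=\inf\big\{\langle Q_\theta(\xi,\zeta_s,\vartheta_s)\rangle_{\rho_s}:\ \xi\text{ admissible for }\rho_s\big\},
\]
and otherwise put $\cG_s:=\infty$. By Lemma \ref{lem:fibre} the infimum can be taken over a countable family, so $\cG$ is measurable. By ellipticity and \eqref{interp},
\begin{equation}\label{Glower}
\cG_s\ge c\|m(\rho_s)\|_{H^1}^2-C.
\end{equation}

\begin{proposition}\label{prop:tube}
For $0<t\le T$,
\[
\lim_{\delta\to0}\limsup_N\frac1{s_N}\log\E^\vartheta_\gamma\Big[e^{\theta s_N\int_0^t\cC_s(\eta_s)ds}\,1_{\cT_t(\rho,\delta)}\Big]\le-\Sigma_t,
\]
where
\begin{equation}\label{Sigma}
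\Sigma_t:=\tfrac12\cH(\rho_0)+\tfrac12\cH(\rho_t)-\cA_\gamma(\rho_0)+\mathsf L_t(H,\rho)+\int_0^t\cG_s\,ds\in(-\infty,\infty].
\end{equation}
\end{proposition}

\begin{proof}
Let $O_s:=\{\eta:\dist(\pi^N,\rho_s)<\delta\}$, and fix $b$ such that $O_0\subset X_{N,b}$ for small $\delta$. For $n\ge1$, apply \eqref{FK} with $U$ from \eqref{U} and
\[
f_0=1_{O_0}\frac{d\Pi^N_\gamma}{d\Pi^N},\qquad V_s=s_N\big(\theta\cC_s-n\dist(\pi^N,\rho_s)\big).
\]
On the tube the penalty is at most $s_Nn\delta T$. By Cauchy--Schwarz, the expectation is at most
\begin{equation}\label{CS}
e^{s_Nn\delta T}\,\E_\Pi[f_t1_{O_t}]\le e^{s_Nn\delta T}\,\|e^{-U_t}1_{O_t}\|\,\|f_0e^{U_0}\|\exp\Big(s_N\int_0^t\lambda_{N,n}(s)\,ds\Big),
\end{equation}
where
\[
\lambda_{N,n}(s):=\sup_{u\in\cU_{N,b}}\Big\{\cE^N_s(u)+\E_\Pi\big[u^2\big(s_N^{-1}\partial_sU_s-n\dist(\pi^N,\rho_s)\big)\big]\Big\}.
\]
By \eqref{static}, as $N\to\infty$ and then $\delta\to0$, the exponential rate of the product of the two norms in \eqref{CS} is at most
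\[
-\langle H_t,\rho_t\rangle-\tfrac12\cH(\rho_t)+\cA_\gamma(\rho_0)+\langle H_0,\rho_0\rangle-\tfrac12\cH(\rho_0).
\]
The functions $\lambda_{N,n}$ decrease in $n$, and are uniformly bounded above by Lemma \ref{lem:energy}. By Fatou's lemma and monotone convergence, it remains to show that
\[
\lambda(s):=\lim_{n\to\infty}\limsup_N\lambda_{N,n}(s)\le\langle\partial_sH_s,\rho_s\rangle-\cG_s .
\]
Suppose $\lambda(s)>-\infty$. Choose $N_n\uparrow\infty$ and $u^n\in\cU_{N_n,b}$ for which the expression in braces is at least $\lambda(s)-1/n$. By Lemma \ref{lem:energy}, their Dirichlet forms are bounded and $\E_\Pi[(u^n)^2\dist(\pi^{N_n},\rho_s)]\le C/n$. So Theorem \ref{thm:two} applies with $\pi=\rho_s$. The term containing $\partial_sU$ converges to $\langle\partial_sH_s,\rho_s\rangle$. Expanding $Q_\theta$ in Lemma \ref{lem:energy} and using \eqref{two}, we get $\limsup_n\cE^{N_n}_s(u^n)\le-\langle Q_\theta(\xi,\zeta_s,\vartheta_s)\rangle_{\rho_s}\le-\cG_s$ along a subsequence.
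\end{proof}

\subsection{Upper Bound}
We show that every continuous path satisfies
\begin{equation}\label{localUB}
\lim_{\delta\to0}\limsup_Ns_N^{-1}\log\PP_\gamma(\cT_T(\rho,\delta))\le-\cI_\gamma(\rho).
\end{equation}
Apply Proposition \ref{prop:tube} with $\vartheta=0$ and $t=T$. By \eqref{Glower}, we may assume that $\rho\in\cR$ and $\cH(\rho_0)<\infty$.

\step{1. The saddle point}
Fix a smooth $H$. On $\{\rho>0\}$ put $p=\nabla m(\rho)/m(\rho)$ and $q=\nabla H$. Using the correctors at density $\rho(t,x)$, define elements of $\HH[\rho]$ by
\[
\xi^\circ:=\tfrac12(w_{p+q}+w^*_{p-q})\in\ell_p+\cP_\rho,\qquad \zeta^\circ:=\tfrac12(w_{p+q}-w^*_{p-q})\in\ell_q+\cP_\rho .
\]
Let $\xi=\xi^\circ+\xi'$ and $\zeta=\zeta^\circ+\zeta'$ with $\xi',\zeta'\in\cP_\rho$. The corrector equations and \eqref{ahat} give
\begin{align*}
\nu_\rho[(\xi-\zeta)\cdot A(\xi+\zeta)]&=(p-q)\cdot\hat a(\rho)(p+q)+\nu_\rho[(\xi'-\zeta')\cdot A(\xi'+\zeta')]\\
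&\ge(p-q)\cdot\hat a(\rho)(p+q)-C\nu_\rho|\zeta'|^2 .
\end{align*}
By Lemma \ref{lem:fibre}, we can choose $\zeta$ in \eqref{U} so that $\zeta'$ is arbitrarily small in $\HH[\rho]$. Multiply by $\varphi(\rho)$ and integrate. The antisymmetric part of $\hat a$ contributes $\int\nabla\varphi(\rho)\cdot(\hat a-a)(\rho)\nabla H$, which is zero by Lemma \ref{lem:cont}. Optimising over $H$, the left-hand side of \eqref{localUB} is at most the negative of
\begin{equation}\label{EDI}
\begin{split}
\cH(\rho_0|\gamma)&+\tfrac12\big(\cH(\rho_T)-\cH(\rho_0)\big)+\iint\nabla m(\rho)\cdot a(\rho)\nabla m(\rho)\\
&+\sup_H\Big\{\mathsf L_T(H,\rho)-\iint\varphi(\rho)\nabla H\cdot a(\rho)\nabla H\Big\}.
\end{split}
\end{equation}

\step{2. Completing the square}
We may assume that the supremum is finite. By the Riesz theorem it equals $\frac14\iint W\cdot a(\rho)^{-1}W$ for some $W\in L^2$ with $\partial_t\rho+\nabla\cdot(m(\rho)W)=0$. Lemma \ref{lem:chain} gives $\cH(\rho_T)-\cH(\rho_0)=2\iint W\cdot\nabla m(\rho)$. Put $G:=W+2a(\rho)\nabla m(\rho)$. Then $\rho$ solves \eqref{sk}, and \eqref{EDI} equals
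\[
\cH(\rho_0|\gamma)+\frac14\iint G\cdot a(\rho)^{-1}G\ge\cI_\gamma(\rho).
\]
This proves \eqref{localUB}.

\subsection{Lower Bound}
We show that every continuous path $\bar\rho$ satisfies
\begin{equation}\label{localLB}
\liminf_Ns_N^{-1}\log\PP_\gamma(\cT_T(\bar\rho,\delta))\ge-\cI_\gamma(\bar\rho)\qquad\text{for all }\delta>0.
\end{equation}
By Lemma \ref{lem:approx}, it suffices to take $\bar\rho$ smooth and strictly positive, solving \eqref{sk} with a continuous $G$, and to prove the bound with the cost of this $G$ in place of the infimum in \eqref{rate}. Write $\bar\varphi:=\varphi(\bar\rho)$ and fix $\eps>0$.

\step{1. Construction of the tilt}
Put
\[
H:=-\tfrac12\log\bar\varphi,\qquad E:=\bar\varphi^{-1/2}a(\bar\rho)^{-1}G,\qquad v:=a(\bar\rho)E+2\hat a(\bar\rho)^{\mathsf T}\nabla H .
\]
The field $\bar\varphi v$ is continuous, and differs from the flux in \eqref{sk} by $(\hat a-a)(\bar\rho)\nabla\bar\varphi$. By Lemma \ref{lem:cont},
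\begin{equation}\label{divv}
\nabla\cdot(\bar\varphi v)=-\partial_t\bar\rho .
\end{equation}
By the Lax--Milgram lemma in $\HH[\bar\rho]$, there is $\zeta^\circ\in\ell_{\nabla H}+\cP_{\bar\rho}$ such that $\Theta:=Sw_E+2A^{\mathsf T}\zeta^\circ$ is orthogonal to $\cP_{\bar\rho}$. By \eqref{ahat}, $\nu_{\bar\rho}[\Theta\cdot\ell_p]=\nu_{\bar\rho}[\Theta\cdot w_p]=v\cdot p$ for all $p$. By \eqref{dual} and Lemma \ref{lem:fibre}, we can approximate $\Theta-\ell^v$ in $\HH[\bar\rho]$ by a test field $J$ with $J(t,x,\cdot)\in\cL$. We can also approximate $\zeta^\circ$ by a field $\zeta$ as in \eqref{U}. Define the test field
\begin{equation}\label{tilt}
\vartheta:=\tfrac12S^{-1}\big(\ell^v+J-2A^{\mathsf T}\zeta\big).
\end{equation}
It approximates $\frac12w_E$. By \eqref{ahat}, we can therefore arrange that
\begin{equation}\label{cost}
\mathsf c:=\int_0^T\langle\vartheta\cdot S\vartheta\rangle_{\bar\rho_t}\,dt\le\frac14\iint\bar\varphi\,E\cdot a(\bar\rho)E+\eps=\frac14\iint G\cdot a(\bar\rho)^{-1}G+\eps .
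\end{equation}

\step{2. Law of large numbers for the tilted process}
Apply Proposition \ref{prop:tube} to an arbitrary continuous path $\rho$, with these $H,\zeta,\vartheta$ and with $\bar\rho_0$ in place of $\gamma$. Consider a time $s$ with $m(\rho_s)\in H^1$, and put $R:=m(\rho_s)/m(\bar\rho_s)$. If $\xi$ is admissible for $\rho_s$, then $w:=\xi+\zeta$ lies in $\ell_{\nabla R/R}+\cP_{\rho_s}$, and \eqref{tilt} gives
\[
Q_\theta(\xi,\zeta,\vartheta)=w\cdot Sw-(\ell^v+J)\cdot w-\theta\,\vartheta\cdot S\vartheta .
\]
By Proposition \ref{prop:closed}, $J\cdot w$ has mean zero under $\nu_{\rho_s(x)}$, whatever the value of $\rho_s(x)>0$. Using Jensen's inequality, \eqref{divv} and $\int\partial_s\bar\rho=0$, we get
\begin{align*}
\cG_s+\theta\langle\vartheta\cdot S\vartheta\rangle_{\rho_s}&\ge c_0\int\bar\varphi|\nabla R|^2-\frac12\int\bar\varphi v\cdot\nabla R^2
\ge c\|\nabla R\|_{L^2}^2-\frac12\int\partial_s\bar\rho\,(R^2-1).
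\end{align*}
Since $P'(\log\bar\varphi)=\bar\rho$, the remaining terms of \eqref{Sigma} add up to
\[
\tfrac12\cH(\rho_0|\bar\rho_0)+\tfrac12\cH(\rho_t|\bar\rho_t)+\frac12\int_0^t\langle\partial_s\log\bar\varphi,\rho_s-\bar\rho_s\rangle\,ds .
\]
Hence either $\Sigma_t=\infty$, or
\begin{equation}\label{relent}
\Sigma_t\ge\tfrac12\cH(\rho_t|\bar\rho_t)+\int_0^t\Big(c\|\nabla R\|_{L^2}^2-\frac12\int\frac{\partial_s\bar\rho}{\bar\varphi}\,\Delta_s-\theta\langle\vartheta\cdot S\vartheta\rangle_{\rho_s}\Big)ds,
\end{equation}
where $\Delta_s:=\varphi(\rho_s)-\varphi(\bar\rho_s)-\varphi'(\bar\rho_s)(\rho_s-\bar\rho_s)$.

The values of $\bar\rho$ lie in a compact subset of $(0,\infty)$. As a function of $R$, the quantity $\Delta_s$ vanishes to second order at $1$ and grows at most quadratically, so $|\Delta_s|\le C(R-1)^2$. On $\{\rho_s\le K\}$, the function $(R-1)^2$ is bounded, and is at most $C_K$ times the integrand of $\cH(\rho_s|\bar\rho_s)$. Apply \eqref{interp} to $f=R-1$, absorbing the gradient term. With $y(s):=1\wedge\cH(\rho_s|\bar\rho_s)$ and $\theta=0$, we obtain
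\[
\Sigma_t\ge\tfrac12y(t)-C\int_0^ty(s)\,ds .
\]
If $\rho\ne\bar\rho$, Gronwall's lemma shows that $\Sigma_t>0$ for some $t>0$. So every continuous $\rho\ne\bar\rho$ has a tube whose $\PP^\vartheta_{\bar\rho_0}$-probability tends to zero. Cover the compact set of Proposition \ref{prop:ET} by the tube of radius $\delta$ around $\bar\rho$ and finitely many such tubes. It follows that
\begin{equation}\label{LLN}
\PP^\vartheta_{\bar\rho_0}(\cT_T(\bar\rho,\delta))\to1\qquad\text{for every }\delta>0.
\end{equation}

\step{3. Change of measure}
For $\rho=\bar\rho$ and $\theta=1$, \eqref{relent} gives $\Sigma_T\ge-\mathsf c$. By Proposition \ref{prop:tube}, Chebyshev's inequality and \eqref{LLN},
\begin{equation}\label{costLLN}
\PP^\vartheta_{\bar\rho_0}\Big(\int_0^T\cC_t(\eta_t)\,dt>\mathsf c+\eps\Big)\to0 .
\end{equation}
Record the label $(x,y,y')$ of each jump. By \eqref{static}, the Girsanov formula for jump processes, and the expansion $(1+h)\log(1+h)-h=\frac12h^2(1+O(h))$,
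\[
\log\frac{d\PP^\vartheta_{\bar\rho_0}}{d\PP_\gamma}=s_N\big((\cA_{\bar\rho_0}-\cA_\gamma)(\pi^N_0)+o(1)\big)+M_T+(1+O(N^{-1}))\,s_N\int_0^T\cC_t(\eta_t)\,dt .
\]
Here $M$ is a local martingale under $\PP^\vartheta_{\bar\rho_0}$, with predictable quadratic variation at most $3s_N\int_0^t\cC_s\,ds$. Stop it when $\int_0^t\cC_s\,ds$ first exceeds $\mathsf c+\eps$. Then \eqref{costLLN} and Chebyshev's inequality give $M_T/s_N\to0$ in probability. Moreover $(\cA_{\bar\rho_0}-\cA_\gamma)(\bar\rho_0)=\cH(\bar\rho_0|\gamma)$. So, with tilted probability tending to one, the path lies in $\cT_T(\bar\rho,\delta)$ and the logarithm above is at most $s_N(\cH(\bar\rho_0|\gamma)+\mathsf c+2\eps)$. Together with \eqref{cost}, this proves \eqref{localLB}.

\begin{proof}[Proof of Theorem \ref{thm:LDP} and Corollary \ref{cor:hydro}]
The lower bound for open sets is \eqref{localLB}. Let $\mathcal V\subset\mathbb D$ be closed, let $z<\inf_{\mathcal V}\cI_\gamma$, and take $\cK$ from Proposition \ref{prop:ET}. By \eqref{localUB}, each point of $\cK$ has a tube which either misses $\mathcal V$ or has probability at most $e^{-zs_N}$ for large $N$. Finitely many of these tubes cover a uniform neighbourhood of $\cK$, and the upper bound follows.

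By \eqref{localUB} and \eqref{localLB}, $\cI_\gamma$ is the local decay rate at every continuous path, so it is lower semicontinuous on such paths. By \eqref{localLB}, $\{\cI_\gamma<z\}\subset\cK$ for the set $\cK$ corresponding to any $z$. Hence $\cI_\gamma$ has compact sublevel sets. In particular it has a zero. Its zeros are the solutions in Corollary \ref{cor:hydro}, and there is only one by Lemma \ref{lem:unique}. The upper bound gives the exponential convergence.
\end{proof}

\appendix
\section{Some Facts on the Skeleton Equation}\label{app}

For $\rho\in\cR$ we write $\nabla\rho:=\nabla m(\rho)/m'(\rho)$ on $\{\rho>0\}$. Recall that $\nabla m(\rho)=0$ almost everywhere on $\{\rho=0\}$. We use the explicit nonlinearity
\[
\psi(r):=\chi r+r^\alpha,\qquad\sigma:=\psi^{1/2}.
\]
By Lemma \ref{lem:phi}, $\psi'\asymp\varphi'$ and $\psi\asymp\varphi$, so $\sigma(r)$ is a bi-Lipschitz function of $m(r)$. Let $\cH_\psi$ be defined like $\cH$, with $\psi$ in place of $\varphi$. Both entropies are finite exactly on $L\log L$.

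\begin{lemma}[Chain Rule]\label{lem:chain}
Let $\rho\in\cR$ satisfy $\cH(\rho_0)<\infty$ and $\partial_t\rho+\nabla\cdot j=0$, where $j=m(\rho)W$ and $W\in L^2$. Then $\rho_t$ has a density for every $t$. If $B(t,x,r)$ is smooth and $\partial_r^2B=0$ for $r\notin[1/M,M]$, then for every $t$,
\begin{equation}\label{chain}
\int B(t,x,\rho_t)-\int B(0,x,\rho_0)=\int_0^t\!\!\int(\partial_sB)(\rho)+j\cdot\big((\nabla_x\partial_rB)(\rho)+\partial_r^2B(\rho)\nabla\rho\big).
\end{equation}
Moreover $\cH(\rho_t)-\cH(\rho_0)=\int_0^t\int_{\{\rho>0\}} j\cdot\nabla\varphi(\rho)/\varphi(\rho)$, and the same holds for $\cH_\psi$ and $\psi$.
\end{lemma}

\begin{proof}
First let $t$ be a time at which $\rho_t$ has a density. Let $f^\eps$ denote convolution in space with the rescaling at scale $\eps$ of the probability density $\iota\propto\exp(-\sqrt{1+|x|^2})$ on $\R^d$. Since $|\nabla\iota|\le\iota$,
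\begin{equation}\label{kernel}
|\nabla f^\eps|\le\eps^{-1}|f|^\eps .
\end{equation}
Identity \eqref{chain} holds for $(\rho^\eps,j^\eps)$, and all terms clearly converge except the integral of $\partial_r^2B(\rho^\eps)\,j^\eps\cdot\nabla\rho^\eps$. Abbreviate $m=m(\rho)$, and put $Y:=((|\nabla m|^2)^\eps)^{1/2}$ and $Z:=((|W|^2)^\eps)^{1/2}$. These converge in $L^2$ to $|\nabla m|$ and $|W|$.

Fix a point at which $1/M\le\rho^\eps\le M$, and let $\bar m$ be the value of $m^\eps$ there. The density $\iota$ is log-concave, so it satisfies a Poincar\'e inequality \cite{Bo}. At this point, therefore,
\[
((m-\bar m)^2)^\eps\le C\eps^2Y^2 .
\]
By Markov's inequality, $\{\rho\le2M\}$ carries at least half of the weight of the kernel. Hence $((m^2)^\eps)^{1/2}\le C(1+\eps Y)$, and $|j^\eps|\le C(1+\eps Y)Z$. Let $c_2>0$ be small.

If $\eps Y\ge c_2$, then \eqref{kernel} gives $|\nabla\rho^\eps|\le M/\eps$, so $|j^\eps||\nabla\rho^\eps|\le CYZ$.

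Suppose $\eps Y<c_2$. Since $\rho\le1/(2M)+Cm^2$, we have $(m^2)^\eps\ge c$. For $c_2$ small enough, $\bar m$ thus lies in a fixed compact subset of $(0,\infty)$. The inverse $F$ of $r\mapsto m(r)$ is smooth on $(0,\infty)$ and grows at most quadratically, so
\[
|\rho-F(\bar m)-F'(\bar m)(m-\bar m)|\le C(m-\bar m)^2 .
\]
Applying \eqref{kernel} to this remainder gives
\begin{equation}\label{comm}
|\nabla\rho^\eps-F'(\bar m)(\nabla m)^\eps|\le C\eps Y^2 .
\end{equation}
In particular $|\nabla\rho^\eps|\le CY$, and again $|j^\eps||\nabla\rho^\eps|\le CYZ$.

The remaining integrand is thus dominated by $CYZ$, which converges in $L^1$. Along a subsequence $\eps Y^2\to0$ almost everywhere, and \eqref{comm} identifies the pointwise limit. This proves \eqref{chain} at time $t$.

Next approximate the integrand of $\cH$ from below, by multiplying its second derivative by cutoffs which increase to one and integrating twice from its minimum. The right-hand integrand in \eqref{chain} is dominated by $C|W||\nabla m|$, so the entropy identity follows at time $t$, and likewise for $\cH_\psi$. Thus $\cH(\rho_t)$ is bounded on a dense set of times. By lower semicontinuity it is bounded at all times, so every $\rho_t$ has a density and the argument applies to every $t$.
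\end{proof}

\begin{lemma}[Smooth Approximation]\label{lem:approx}
Let $\rho\in\cR$ solve \eqref{sk}, with $\cH(\rho_0)<\infty$ and $G=0$ on $\{\rho=0\}$. There are smooth, strictly positive $\rho^n$, solving \eqref{sk} with continuous controls $G^n$, such that
\[
\sup_{t\le T}\|\rho^n_t-\rho_t\|_{L^1}\to0,\qquad\cH(\rho^n_0|\gamma)\to\cH(\rho_0|\gamma),\qquad a(\rho^n)^{-1/2}G^n\to a(\rho)^{-1/2}G\ \text{ in }L^2 .
\]
\end{lemma}

\begin{proof}
\step{1. An isotropic equation}
Write the flux of $\rho$ as $j=-\nabla\psi(\rho)+\sigma(\rho)f$. Then $f\in L^2$, and we take $f=0$ on $\{\rho=0\}$. Choose smooth $f_n\to f$ in $L^2$, and cutoffs $\omega_n\in C_c^\infty((0,\infty),[0,1])$ equal to one on $[1/n,n]$. Let $\rho_0^n$ be $1/n$ plus the mollification of $\rho_0$ at scale $1/n$. Then $\rho^n_0\to\rho_0$ in $L^1$, and both entropies converge by Jensen's inequality and uniform integrability. Let $\rho^n$ solve
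\[
\partial_t\rho^n+\nabla\cdot j^n=0,\qquad j^n:=-\nabla\psi(\rho^n)+\sigma(\rho^n)\tilde f_n,\qquad\tilde f_n:=\omega_n(\rho^n)f_n .
\]
All sufficiently small and sufficiently large positive constants are solutions. By the comparison principle, $\rho^n$ stays in a compact subset of $(0,\infty)$, where the equation is uniformly parabolic with smooth coefficients. It therefore has a smooth solution on $[0,T]$, see \cite[Chapter V]{LSU}. We have
\begin{equation}\label{entn}
\cH_\psi(\rho^n_T)+4\iint|\nabla\sigma(\rho^n)|^2=\cH_\psi(\rho^n_0)+2\iint\tilde f_n\cdot\nabla\sigma(\rho^n).
\end{equation}
With \eqref{interp}, this bounds $\sigma(\rho^n)$ in $L^2_tH^1_x$. By Lemma \ref{lem:chain}, identity \eqref{entn} also holds for $(\rho,f)$.

\step{2. Stability in $L^1$}
For $\delta\le\frac12$, let $\beta$ be smooth and convex, with $\beta(r)=|r-1|$ for $|r-1|\ge\delta$ and $\beta''\le C/\delta$. Put $R:=\rho/\rho^n$, and apply \eqref{chain} to $B(t,x,r)=\rho^n\beta(r/\rho^n)$. Here $\partial_sB=-(\beta-R\beta')(R)\,\nabla\cdot j^n$. Integrating this term by parts gives
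\[
\int\rho^n_t\beta(R_t)-\int\rho^n_0\beta(R_0)=\int_0^t\!\!\int\beta''(R)\,\nabla R\cdot(j-Rj^n).
\]
Only the set $\{|R-1|\le\delta\}$ contributes. There $\nabla R=R\,\Gamma$ with $\Gamma:=\nabla\rho/\rho-\nabla\rho^n/\rho^n$, and
\[
j-Rj^n=-\rho\psi'(\rho)\Gamma-R\big(\psi'(\rho)-\psi'(\rho^n)\big)\nabla\rho^n+\sigma(\rho)f-R\sigma(\rho^n)\tilde f_n .
\]
On this set, $\psi'(\rho)=\psi'(\rho^n)(1+O(\delta))$ and $R\sigma(\rho^n)=\sigma(\rho)(1+O(\delta))$. Also $\rho\psi'(\rho)\ge\sigma(\rho)^2$. Consequently
\begin{align*}
\Gamma\cdot(j-Rj^n)&\le-\sigma(\rho)^2|\Gamma|^2+C\sigma(\rho)|\Gamma|\big(\delta|\nabla\sigma(\rho^n)|+\delta|f_n|+|f-\tilde f_n|\big)\\
&\le C\big(\delta^2|\nabla\sigma(\rho^n)|^2+\delta^2|f_n|^2+|f-\tilde f_n|^2\big).
\end{align*}
On the same set, $|f-\tilde f_n|\le|f-f_n|+|f|1(\rho\notin[2/n,n/2])$, and this bound tends to zero in $L^2$. Since $0\le\beta(r)-|r-1|\le\delta$, we conclude that $\limsup_n\sup_t\|\rho_t-\rho^n_t\|_{L^1}\le C\delta$. Now let $\delta\to0$.

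\step{3. Convergence of the cost}
Pass to a subsequence along which $\rho^n\to\rho$ almost everywhere. Then $\tilde f_n\to f$ strongly and $\nabla\sigma(\rho^n)\to\nabla\sigma(\rho)$ weakly in $L^2$. The right-hand side of \eqref{entn} thus converges to its value for $(\rho,f)$. Both terms on the left are lower semicontinuous, so each converges, and $\nabla\sigma(\rho^n)\to\nabla\sigma(\rho)$ strongly.

The path $\rho^n$ solves \eqref{sk} with the continuous control
\[
G^n:=\frac{j^n+a(\rho^n)\nabla\varphi(\rho^n)}{m(\rho^n)}=\frac\sigma m(\rho^n)\Big(\tilde f_n+2\Big(\frac{\varphi'}{\psi'}\,a-\mathrm{Id}\Big)(\rho^n)\nabla\sigma(\rho^n)\Big).
\]
The same formula expresses $G$ through $(\rho,f)$. The coefficients are bounded and continuous on $(0,\infty)$, and $f$ and $\nabla\sigma(\rho)$ vanish on $\{\rho=0\}$. The last convergence follows.
\end{proof}

The final lemma uses the doubling of variables for anisotropic diffusions, as in \cite{CP}.

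\begin{lemma}\label{lem:unique}
Equation \eqref{sk} with $G=0$ and $\rho_0=\gamma\in C(\T,(0,\infty))$ has at most one solution in $\cR$.
\end{lemma}

\begin{proof}
Apply \eqref{chain} with a convex $B(r)\ge0$ which vanishes exactly on $[\min\gamma,\max\gamma]$. This shows that every solution takes values in that interval. It therefore lies in $L^2_tH^1_x\cap H^1_tH^{-1}_x$ and solves $\partial_t\rho=\nabla\cdot(D(\rho)\nabla\rho)$, where $D:=a\varphi'$ is continuous.

Let $\rho=\rho_t(x)$ and $\rho'=\rho'_t(x')$ be two solutions. Let $k=k(x-x')$ be a smooth mollifier, and let $\beta$ be smooth and convex with $\beta(r)=|r|$ for $|r|\ge\delta$. Put $K(r,r'):=D(r)+D(r')-2D(r)^{1/2}D(r')^{1/2}$. Using $\nabla_xk=-\nabla_{x'}k$ and integrating by parts,
\[
\frac d{dt}\iint k\,\beta(\rho-\rho')=\iint k\,\beta''(\rho-\rho')\Big(\nabla\rho\cdot K(\rho,\rho')\nabla\rho'-\big|D(\rho)^{1/2}\nabla\rho-D(\rho')^{1/2}\nabla\rho'\big|^2\Big),
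\]
where the integrals are over $x,x'$. The vector $\beta''(\rho-\rho')K(\rho,\rho')\nabla\rho'$ is the row-wise divergence in $x'$ of the matrix $\int_\rho^{\rho'}\beta''(\rho-r)K(\rho,r)\,dr$. This matrix tends to zero uniformly as $\delta\to0$, because $K$ is continuous and vanishes on the diagonal. One more integration by parts in $x'$ shows that the first term vanishes in the limit. Hence $\iint k|\rho-\rho'|$ does not increase. Letting $k$ tend to a point mass proves the claim.
\end{proof}

\end{document}
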